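# The bracket ring of a regular matroid is an integral domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove White's conjecture from the 1970s that the bracket ring of a regular (unimodular) matroid has zero radical. Over the integers, this ring is the semigroup ring of the base polytope. We also obtain White's symmetric exchange conjecture for all regular matroids and for basis sequences of every length. The proof is an induction along Seymour's decomposition.

## 1. Introduction

Let $M$ be a matroid of rank $r\ge1$ on $E$. Its *bracket ring* $\mathcal B(M)$ [W1] is the commutative ring generated by symbols $[e_1\dots e_r]$ with $e_i\in E$. These symbols are alternating, vanish unless $\{e_1,\dots,e_r\}$ is a basis, and satisfy the *syzygies*
$$[e_1\dots e_r][f_1\dots f_r]=\sum_{i=1}^r[f_i\,e_2\dots e_r][f_1\dots f_{i-1}\,e_1\,f_{i+1}\dots f_r].$$
The ring is graded by $\mathbb N^E$.

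Suppose that $M$ is regular, and represent it by an integer matrix $A$ with $r$ rows and all maximal minors in $\{0,\pm1\}$. There is a homomorphism
$$\mathrm{ev}:\mathcal B(M)\to\mathbb Z[\xi_e:e\in E],\qquad [B]\mapsto\det(A_B)\prod_{e\in B}\xi_e .$$
Its image is the *basis monomial ring*, the semigroup ring of the base polytope of $M$.

**Theorem 1.** *For every regular matroid, $\mathrm{ev}$ is injective. In particular, $\mathcal B(M)$ is an integral domain.*

The theorem persists over any coefficient field. It also persists if multi-element Plücker relations are added to the definition, since these lie in the kernel of ev. Geometrically, the Plücker relations and the non-basis coordinates generate the ideal of the torus orbit closure of $A$ in the Grassmannian.

A *symmetric exchange* replaces bases $B,B'$ by bases $B-e+f$ and $B'-f+e$.

**Corollary 2.** *In a regular matroid, any two sequences of $k$ bases with the same multiset union are connected by symmetric exchanges.*

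### Previous results

White proved that the radical of $\mathcal B(M)$ is prime for regular $M$, and that the quotient is the basis monomial ring [W1, W2]. He conjectured that the radical is zero (see [W2, p. 292]). Assuming this, he showed that the bracket ring is Cohen–Macaulay, so Theorem 1 makes that result unconditional. Over a field, with all Plücker relations imposed, the ring is known to be a domain for skew Schubert matroids [St] and for positroids [KLS]. Neither class contains $M(K_4)$. I know of no earlier proof of the conjecture.

Corollary 2 is the regular case of another conjecture of White [W3]. That conjecture is known for graphic matroids [Bl], signed-graphic matroids [Mc], strongly base orderable matroids [LM] and paving matroids [YY], among others. For regular matroids, Bérczi, Mátravölgyi and Schwarcz [BMS] proved the case $k=2$ and left longer sequences open. Larson [La] disproved it for binary matroids, so "regular" cannot be weakened to "binary".

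The text of the very recent preprint [X] was not available to me, and it may overlap with Corollary 2. Theorem 1 requires more than exchange connectivity: a syzygy may have many terms, so it does not directly identify monomials that differ by an exchange.

### Method

Nill [N] bounded the number of vertices of unimodular polytopes by induction along Seymour's decomposition. He counts columns in the basic pieces and transports linear functionals from a sum to its summands. We apply this strategy to the relations of the base polytope.

Section 3 treats degree two. Its reductions to tight sets, triads and a graphic leaf follow the pattern of [BMS]. Section 4 carries all higher degrees across 3-sums.

## 2. Decomposition facts

Write $\lambda(X)=r(X)+r(E-X)-r(M)$. This function is invariant under duality. We use the following results of Seymour [Se]; see also [O, §§8.3, 9.3, 13.1].

**(S1)** A regular matroid that is not 3-connected is a direct sum or 2-sum of regular matroids with fewer elements. A 3-connected regular matroid is graphic, cographic or $R_{10}$, or it has a partition $(E_1,E_2)$ with $\lambda(E_1)=2$ and $|E_1|,|E_2|\ge6$.

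**(S2)** Let $M$ be 3-connected and regular, and let $(E_1,E_2)$ be a partition with $\lambda(E_1)=2$ and $|E_1|,|E_2|\ge4$. Then $M$ is the 3-sum of regular matroids $M_i$ on $E_i\cup T$, where $T=\{t_1,t_2,t_3\}$ is a triangle of $M_i$ spanned by $E_i$.

The matroid $R_{10}$ is signed-graphic. Its elements are the edges of $K_5$, and its bases are the connected spanning subgraphs with five edges whose cycle is odd.

In the situation of (S2), put $r_i=r(E_i)$. Represent $M_i$ by a totally unimodular matrix in standard form with respect to a basis containing $t_1,t_2$. After sign changes, $t_3=t_1+t_2$. Glue the two matrices along the rows of $t_1,t_2$, and delete $T$. This gives
$$A=\begin{pmatrix}*&0\\ *&*\\ 0&*\end{pmatrix},$$
with column blocks $E_1,E_2$ and row blocks $P_1,P_0,P_2$ of sizes $r_1-2,\ 2,\ r_2-2$. Let $V=\mathbb Q^{P_0}$ be the span of $T$.

For $X\subseteq E_i$ we use the following notation.

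- If $|X|=r_i$, then $\langle X\rangle$ is the determinant of $X$ on the rows $P_i\cup P_0$.
- If $|X|=r_i-2$, then $\langle X\rangle$ is the determinant of $X$ on the rows $P_i$.
- If $|X|=r_i-1$, then $v_X\in V$ is defined by $\det(X,u)=\det(v_X,u)$ for all $u\in V$.

For $X_i\subseteq E_i$ with $|X_1|+|X_2|=r$, Laplace expansion gives
$$\pm\det A_{X_1\cup X_2}=\begin{cases}\langle X_1\rangle\langle X_2\rangle&\text{if }|X_1|\in\{r_1-2,r_1\},\\ \det(v_{X_1},v_{X_2})&\text{if }|X_1|=r_1-1,\\0&\text{otherwise.}\end{cases}\tag{1}$$
Since $\det(v_X,t_j)\in\{0,\pm1\}$ for all $j$, we have $v_X\in\{0,\pm t_1,\pm t_2,\pm t_3\}$. Hence all maximal minors of $A$ lie in $\{0,\pm1\}$. The matrix $A$ represents $M$ modulo 2, and therefore also over $\mathbb Q$.

A *part* is an independent set $X\subseteq E_i$ such that $X\cup T$ spans $M_i$. It is *low*, *middle* or *high* according as $|X|$ is $r_i-2$, $r_i-1$ or $r_i$. A middle part has *type* $j$ if $v_X=\pm t_j$, that is, if it spans $t_j$. By (1), a basis of $M$ consists of one part from each side: either one high and one low, or two middle parts of different types.

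## 3. Degree two

### 3.1 Harmonic functions

For a function $f$ from the subsets of $E$ to an abelian group, put
$$Df(X)=\sum_{e\notin X}f(X+e),\qquad Uf(X)=\sum_{e\in X}f(X-e).$$
On functions supported on $i$-sets, $DU-UD$ is multiplication by $|E|-2i$.

Let $|E|=2r$. A function supported on $r$-sets is *harmonic* if $Df=Uf=0$. It is *symmetric* if $f(E-B)=(-1)^rf(B)$ for all $B$. Order $E$. For every $r\times 2r$ matrix $A$, the function
$$\delta_A(B)=\operatorname{sgn}(B,E-B)\det A_B\det A_{E-B}$$
is symmetric. The syzygies say that $D\delta_A=0$, and symmetry then gives $U\delta_A=0$.

A *block basis* is a basis whose complement is a basis. A *harmonic function on $M$* is a harmonic function supported on the block bases of $M$.

**Theorem 3.** *Let $M$ be regular of rank $r$, with $2r$ elements. A harmonic function on $M$ that vanishes at some block basis is zero.*

Equivalently, every harmonic function on $M$ is $\delta_A$ times a fixed group element. In particular, it is symmetric.

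**Lemma 4.** *Let $f$ be harmonic on an arbitrary matroid $N$ with a triad $\{1,2,3\}=\{i,j,l\}$. For sets $X,Y$ avoiding the triad, put*
$$\varphi_i(X)=f(X+i),\qquad\varphi_i(Y+l)=-f(Y+j+l).$$
*Then $\varphi_i$ is harmonic on $N\backslash i/j$.*

*Proof.* The maps $X\mapsto X+i$ and $Y+l\mapsto Y+j+l$ identify the block bases of $N\backslash i/j$ with the block bases of $N$ that meet the triad in $\{i\}$ or $\{j,l\}$.

Write $f_i=f(\cdot+i)$ and $f_{jl}=f(\cdot+j+l)$. Every block basis meets the triad in one or two elements, so $Df=Uf=0$ gives
$$f_1+f_2+f_3=0,\qquad f_{12}+f_{13}+f_{23}=0,\tag{2}$$
together with
$$Df_{jl}=0,\quad Uf_i=0,\quad Df_i=-f_{ij}-f_{il}=f_{jl},\quad Uf_{jl}=-f_j-f_l=f_i .$$
These last four equations say that $D\varphi_i=U\varphi_i=0$. ∎

**Lemma 5.** *Let $N$ have rank $r$ and $2r$ elements. Suppose it is represented by a rational matrix with zero column sums in which one column has at most three nonzero entries and all others have at most two. Then every harmonic function on $N$ is symmetric.*

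*Proof.* We induct on $r$, the case $r=0$ being trivial. There are at least $r+1$ nonzero rows and at most $4r+1$ nonzero entries. So $N$ has a cocircuit of size at most three.

If $N$ has a coloop, there is no block basis.

If $\{1,2\}$ is a cocircuit, every block basis contains exactly one of its elements. Then $f(\cdot+1)=-f(\cdot+2)$, and this function is harmonic on $N\backslash\{1,2\}$. Its symmetry gives the symmetry of $f$.

For a triad, apply Lemma 4 for each $i$, choosing $j$ different from the exceptional column. Contracting $j$ amounts to replacing two rows by their sum, so the hypothesis is preserved. Thus each $\varphi_i$ is symmetric, and so is $f$. ∎

### 3.2 A graphic leaf

For a matroid of rank $r$ with $2r$ elements, consider the condition
$$|X|<2r(X)\quad\text{for all }\emptyset\ne X\subsetneq E.\tag{3}$$
It is self-dual, since $2r^*(X)-|X|=2r(E-X)-|E-X|$.

**Lemma 6.** *Let $M\not\cong R_{10}$ be 3-connected and regular, with $2r>0$ elements. Assume (3), and assume there is no circuit or cocircuit of size at most three. After possibly dualizing, $M$ has a partition as in (S2) such that*
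$$|E_1|=2r_1-1,\qquad M|E_1=M(G),\qquad M/E_2=M(G/W).$$
*Here $G$ is a connected graph, and $G/W$ is obtained by identifying a set $W$ of three vertices.*

*Proof.* A connected graph with $r+1$ vertices and $2r$ edges has a vertex of degree at most three. So $M$ is neither graphic nor cographic.

By (S1), we can choose a smallest set $E_1$ with $|E_1|\ge3$ and $\lambda(E_1)\le2$, and its complement $E_2$ is at least as large. Sets of size at most three have $\lambda(X)=|X|$. Hence $|E_1|\ge4$, (S2) applies, and
$$\lambda(X)\ge\min(|X|,3)\quad\text{for all }X\subsetneq E_1.\tag{4}$$
On subsets of $E_1$, the connectivity functions of $M$ and $M_1$ agree.

Let $(X,Y)$ be a partition of $M_1$, labelled so that $|Y\cap T|\ge2$. Since $Y$ spans $T$, we have $\lambda(X-T)\le\lambda_{M_1}(X)$. By (4), $M_1$ therefore has no 3-separation with both sides of size at least six.

The same inequality, together with $\lambda(E_1)=2$, shows that a 1- or 2-separation of $M_1$ would make some $t\in T$ a loop, a coloop, or parallel or in series with some $e\in E_1$. As $T$ is a triangle, only the parallel case is possible. But then $\lambda(E_1-e)\le2$, contrary to (4). So $M_1$ is 3-connected. It contains a triangle and $R_{10}$ does not, so by (S1) it is graphic or cographic.

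If $M_1$ is graphic, obtain $G$ by deleting the edges of $T$, and let $W$ be the vertex set of $T$.

Otherwise $M_1=M^*(H)$, where $H$ is simple and 3-connected and $T$ is a bond. The set of edges inside either shore of $T$ has $\lambda\le2$. Since $H$ is simple with minimum degree at least three, a shore with more than one vertex contains at least three edges. By (4), one shore is a single vertex $v$. Now dualize $M$, and take $G=H-v$, with $W$ the set of neighbours of $v$.

In either case, vertices outside $W$ have degree at least four, because cocircuits of $M/E_2$ are cocircuits of $M$. Vertices in $W$ have degree at least two, because a coloop $e$ of $M|E_1$ would give $\lambda(E_1-e)\le2$. Thus $2|E_1|\ge4(r_1-2)+6$, and (3) forces $|E_1|=2r_1-1$. ∎

### 3.3 Proof of Theorem 3

We induct on $|E|$, the case $|E|\le2$ being clear. The statement is self-dual, since $M$ and $M^*$ have the same block bases. Let $f$ vanish at a block basis.

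**Case 1: (3) fails for some $X$.** The block bases of $M$ are the unions of a block basis of $M|X$ and a block basis of $M/X$. Fixing either one gives a harmonic function of the other. Two applications of induction give $f=0$.

Assume (3) from now on. Then $M$ is connected and has no circuit or cocircuit of size at most two.

**Case 2: $M$ has a triad or a triangle.** By duality, let $\{1,2,3\}$ be a triad. By Lemma 4 and induction, we may assume that $\varphi_1=0$ and that some $X+1$ is a block basis, with $X$ avoiding the triad.

Equation (2) for $\delta_A$ shows that exactly one of $X+2$ and $X+3$ is a block basis, say $X+2$. Equation (2) for $f$ gives $f(X+2)=0$, so $\varphi_2=0$ by induction. Now (2) gives $f=0$.

**Case 3: $M=R_{10}$.** The block bases are the pentagons and the bulls of $K_5$. A bull is a triangle with pendant edges at two different vertices.

A four-edge path lies in exactly two block bases, a pentagon and a bull. A triangle with one pendant edge lies in exactly two, both bulls. Since $Df=0$, zeros propagate across each such pair. In particular, they propagate along
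$$(1,2,3,4,5),\quad\{34,45,35,15,23\},\quad\{34,45,35,15,24\},\quad(1,2,4,3,5),$$
where the first and last entries are pentagons. Adjacent transpositions connect all pentagons, and every bull contains a four-edge path. Hence $f=0$.

**Case 4: all remaining matroids.** Either $M$ is a 2-sum of smaller matroids $M_i$ on $E_i+z$, or, after possibly dualizing, it has the partition of Lemma 6. In both situations $|E_1|=2r_1-1$, where $r_1=r(E_1)$. For a 2-sum, this follows by applying (3) to both sides.

Write $f=f^-+f^+$ according as $|B\cap E_1|$ is $r_1-1$ or $r_1$. Regard these as functions of the pair $(B\cap E_1,B\cap E_2)$. Let $D_i,U_i$ act on the $i$th argument. Then
$$D_1f^-=U_2f^-=U_1f^+=D_2f^+=0,\qquad U_1f^-=-U_2f^+,\qquad D_1f^+=-D_2f^-.\tag{5}$$
It follows that $U_1^2f^-=D_1^2f^+=D_2^2f^-=0$.

Below, $S,F\subseteq E_1$ have sizes $r_1-1,r_1$, and $R,Z\subseteq E_2$ have sizes $r-r_1+1,r-r_1$. Define functions $\varphi_R,\varphi'_Z$ on subsets of $E_1+z$, and $\psi_S$ on subsets of $E_2+z$, by
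$$\begin{aligned}
\varphi_R(S+z)&=f^-(S,R),&\varphi_R(F)&=-U_1f^-(F,R)=U_2f^+(F,R),\\
\varphi'_Z(F)&=f^+(F,Z),&\varphi'_Z(S+z)&=-D_1f^+(S,Z)=D_2f^-(S,Z),\\
\psi_S(R)&=f^-(S,R),&\psi_S(Z+z)&=-D_2f^-(S,Z).
\end{aligned}$$
All three are harmonic. For $\varphi_R$, the required equations are $D_1f^-=0$, $U_1^2f^-=0$ and $D_1U_1f^-=f^-$. The last follows from the formula for $DU-UD$. The other two checks are the same with $D$ and $U$ interchanged.

Let $\mathcal S$ consist of the sets $S$ that are independent in $M$ and spanning in $M/E_2$, and for which $E_1-S$ is a basis of $M|E_1$. Then $f^-(S,\cdot)=0$ and $f^+(E_1-S,\cdot)=0$ unless $S\in\mathcal S$. Hence $\varphi_R$ and $\varphi'_Z$ are supported on the sets $S+z$ and $E_1-S$ with $S\in\mathcal S$.

For a 2-sum, these sets are the block bases of $M_1$. In the situation of Lemma 6, they are the block bases of the oriented incidence matrix of $G$ extended by a column $z$ with entries $1,1,-2$ on $W$. By induction or by Lemma 5, respectively, $\varphi_R$ and $\varphi'_Z$ are symmetric. Therefore
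$$\varphi_R(E_1-S)=\pm f(S\cup R),\qquad\psi_S(Z+z)=\pm f((E_1-S)\cup Z).\tag{6}$$

Let $S\cup R$ be a block basis. By (6), $\varphi_R$ is harmonic on a smaller regular matroid. This matroid is $M_1$ for a 2-sum. Otherwise it is $M_1|(E_1+t_j)$, where $j$ is the type of $R$ and $z=t_j$. Likewise, $\psi_S$ is harmonic on $(M/S)|(E_2+e)$, where $S+e$ is a basis of $M|E_1$ and $z=e$.

So if $f(S\cup R)=0$, induction gives $\varphi_R=0$ and $\psi_S=0$. Then $f$ vanishes at all block bases $S'\cup R$ and $S\cup R'$. By (6), it also vanishes at the complement of $S\cup R$.

Replacing $f$ by $B\mapsto f(E-B)$ if necessary, we may assume that the given zero has the form $S\cup R$. It remains to show that the bipartite graph whose edges are the block bases $S\cup R$ is connected, ignoring isolated vertices.

For a 2-sum this graph is complete bipartite. The same holds for a 3-sum if only one type occurs in $\mathcal S$. If all three types occur, any two vertices $R,R'$ have a common neighbour. Finally, suppose that exactly the types 1 and 2 occur. The function $\delta$ of the columns $E_1+t_1$ is then harmonic on $M_1|(E_1+t_3)$. It vanishes at some block bases but not at all of them, contrary to induction. ∎

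### 3.4 Consequences

Put $y_B=\det(A_B)[B]$ for each basis $B$. A *move* replaces two bases by two bases with the same multiset union. Call a matroid *quadratic* if any two multisets of $k$ bases with the same union are connected by moves, for every $k$. This property is self-dual.

**Proposition 7.** *Let $M$ be regular. Then $\mathrm{ev}$ is injective in degrees at most two. Two monomials in the $y_B$ are equal in $\mathcal B(M)$ exactly when they are connected by moves. Hence Theorem 1 holds for $M$ if and only if $M$ is quadratic.*

*Proof.* Degrees zero and one are clear. Fix the multidegree of a product of two bases, with intersection $C$ and symmetric difference $E'$. The function
$$B\mapsto\operatorname{sgn}(B,E'-B)\,[C,B]\,[C,E'-B]\in\mathcal B(M)$$
is symmetric by commutativity, and it is killed by $D$ because of the syzygies. So it is harmonic on $(M/C)|E'$. By Theorem 3, all products of two bases of this multidegree agree up to sign. This proves injectivity in degree two.

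The ring $\mathcal B(M)$ is the quotient of $\mathbb Z[y_B]$ by an ideal generated by quadrics. We have just shown that the degree-two part of this ideal is spanned by the binomials of all moves. The remaining assertions follow. ∎

## 4. Higher degrees across a 3-sum

**Proposition 8.** *In the situation of (S2), suppose that all regular matroids with fewer elements than $M$ are quadratic. Then $M$ is quadratic.*

We use Shibata's theorem [Sh] that parallel extensions and 2-sums of quadratic matroids are quadratic.

Fix a multiset $x$ that is a union of $k\ge2$ bases. A *configuration on side $i$* is a multiset of $k$ parts of $E_i$ with union $x|E_i$. A *move* on configurations replaces two parts by two parts with the same multiset union. A configuration is *balanced* if it does not contain both a high part and a low part.

Give low, middle and high parts *dimension* $0,1,2$, respectively. Let $\sigma(X)\in\{0,1\}^3$ record which of $t_1,t_2,t_3$ the part $X$ spans. Thus $\sigma(X)$ is zero, a unit vector or $(1,1,1)$. Extend dimension and $\sigma$ additively to multisets of parts.

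All configurations $\mathbf X$ on side $i$ have the same dimension $d_i$, and
$$d_1+d_2=2k,\qquad\sigma_j(\mathbf X)+\sigma_l(\mathbf X)\le d_i\quad(j\ne l).\tag{7}$$
Vector inequalities below are coordinatewise. A scalar stands for a constant vector, and $|\beta|$ is the coordinate sum of $\beta$.

### 4.1 Configurations on one side

**Lemma 9.** *A move replaces any high part $F$ and low part $Z$ by two middle parts of different types. This move does not increase $\sigma$.*

*Proof.* Let $p$ be the projection of the span of $E_i$ onto $V$ along the span of $Z$. Let $(e^*)_{e\in F}$ be the dual basis of $F$. Since
$$\sum_{e\in F}e^*(p(e))=\operatorname{tr}p=2,$$
some $e\in F$ has $e^*(p(e))\ne0$. Then $Z+e$ and $F-e$ are middle parts. The first spans $p(e)\in V$ and the second does not. ∎

**Lemma 10.** *Let $\beta\in\mathbb N^3$ satisfy $|\beta|\le2k-d_i$. The set of configurations on side $i$ with $\sigma+\beta\le k$ is connected by moves within that set.*

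*Proof.* By Lemma 9, it suffices to connect balanced configurations $\mathbf X,\mathbf X'$. They have the same number $h$ of high parts and the same number $m$ of middle parts. Since $h+m\le k$,
$$\bigl|k-\max(\sigma(\mathbf X),\sigma(\mathbf X'))\bigr|\ge3k-3h-2m\ge2k-d_i .$$
So there is an integer vector $b\ge\beta$ with $|b|=2k-d_i$ such that both configurations satisfy $\sigma+b\le k$.

We claim that a configuration satisfies $\sigma+b\le k$ exactly when it extends to $k$ bases of $M_i$ using each $t_j$ exactly $b_j$ times. The inequality is necessary, because $t_j$ can be added only to parts that do not span it.

Conversely, give each part all the $t_j$ that it does not span. Each non-high part must now discard exactly one of them, and $t_j$ must be discarded $k-\sigma_j-b_j\ge0$ times. These numbers sum to the number of non-high parts. Hall's condition holds, because $k-\sigma_j$ parts hold $t_j$, and each non-high part holds at least one of any two elements of $T$. This proves the claim.

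Since $M_i$ is quadratic, the extensions of $\mathbf X$ and $\mathbf X'$ are connected by moves. Restrict these moves to $E_i$. ∎

A pair of middle parts of types $a,b$ is said to have *type $ab$*.

**Lemma 11.** *Consider all pairs of parts of $E_i$ with a fixed multiset union $w$, and let $d$ be their dimension. The following statements hold, as do their images under permutations of $1,2,3$.*

1. *If $d$ is odd, the number of types of middle parts that occur is not two.*
2. *Suppose that $d=2$, that type $11$ occurs, and that some pair is not of type $11$. Then* (a) *type $13$ or $33$ occurs, and* (b) *type $12$ or $13$ occurs.*

*Proof.* Extend $M|E_i$ to a regular matroid $N$ by $4-d$ new elements, each a copy of an element of $T$. Consider products of two brackets that use $w$ and each new element once.

Evaluate these products as products of determinants, keeping the columns of $E_i$ but substituting arbitrary vectors of $V$ for the new elements. Any sum of such evaluations respects alternation and the syzygies. It vanishes on a product unless both brackets meet $E_i$ in parts. If it also vanishes on all products containing a non-basis of $N$, then by Proposition 7 it has *constant absolute value* on products of two bases. In each case we contradict this.

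(1) Suppose that exactly the types 1 and 2 occur.

If $d=3$, add a copy $g_3$ of $t_3$ and evaluate at $g_3=t_1+2t_2$. Every product $[Xg_3][F]$ arising from parts is a product of bases.

If $d=1$, add copies $g_1,g_2,g_3$ of $t_1,t_2,t_3$ and evaluate at $t_1,\ t_2,\ t_1+2t_2$. The non-basis brackets arising from parts are the $[Xg_j]$ with $X$ of type $j\in\{1,2\}$, and these vanish.

The product $[Xg_3][F]$, respectively $[Xg_3][Zg_1g_2]$, has absolute value 2 when $X$ has type 1. It has absolute value 1 when $X$ has type 2. This is a contradiction.

(2a) By Lemma 9, some type $ab\ne11$ occurs. Suppose that $13$ and $33$ do not occur. Then every occurring type other than $11$ contains a 2. Add copies $g,g'$ of $t_j,t_l$, where $j\notin\{1,a\}$ and $l\notin\{1,b\}$, and evaluate at $g=g'=t_2$.

The value is nonzero exactly on the products $[Xg][Yg']$ of type $11$, and these are products of bases. But it is zero on a product of bases of type $ab$, a contradiction.

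(2b) Suppose that $12$ and $13$ do not occur. By (2a) and its mirror image, both $33$ and $22$ occur. Add two copies $g,g'$ of $t_1$, and sum the evaluations at $(t_1,t_2)$ and $(t_2,t_1)$.

This sum vanishes on all products $[F][Zgg']$ and on type $11$, hence on all products containing a non-basis. It is $0$ on type $22$ and $\pm2$ on type $33$, a contradiction. ∎

**Lemma 12.** *Let $c\in\mathbb Z^3$. Suppose that for each $j$ some configuration on side $i$ has $\sigma_j\le c_j$. Suppose also that the three sums $c_j+c_l$ with $j<l$ are at least $d_i$, except that one may equal $d_i-1$. Then some configuration on side $i$ has $\sigma\le c$.*

*Proof.* Suppose not. Then every configuration lies in one of the classes $C_j=\{\sigma_j>c_j\}$. These classes are disjoint by (7), and none contains all configurations. By Lemma 10 with $\beta=0$, some move joins two different classes.

Fix the $k-2$ parts unchanged by this move. Subtract their $\sigma$ from $c$ and their dimension from $d_i$, leaving $d$. We now have a family of pairs as in Lemma 11. Each pair lies in exactly one class, and at least two classes are occupied. The sums $c_j+c_l$ are still at least $d$, except that one may equal $d-1$. Since $\sigma$ is not constant on the family, $d\in\{1,2,3\}$.

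*Suppose $d=2h+1$.* The vector $\sigma$ of a pair is $(h,h,h)$ plus the unit vector of its middle type. If, say, $C_1$ and $C_2$ are occupied, then types 1 and 2 occur and $c_1=c_2=h$. By Lemma 11(1), type 3 occurs. It must lie in $C_3$, so $c_3\le h$. All three sums are then less than $d$, a contradiction.

*Suppose $d=2$ and $c\ge1$.* Only the types $11,22,33$ can occur, and at least two of them do. This contradicts Lemma 11(2b).

*Suppose $d=2$ and some coordinate of $c$ is at most $0$*, say $c_2\le0$. Some other class is occupied, say $C_1$, so $c_1\le1$. The conditions on the sums force $c_1=1$, $c_2=0$ and $c_3\ge2$. Thus type $11$ occurs, and so does a pair from another class. By Lemma 11(2a), type $13$ or $33$ occurs. Such a pair lies in no class, a contradiction. ∎

### 4.2 Fixing one side

**Lemma 13.** *Two monomials $y_{B_1}\cdots y_{B_k}$ of multidegree $x$ are equal in $\mathcal B(M)$ if they induce the same balanced configuration on one side.*

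*Proof.* Let the common configuration be on side 2. Passing to $M^*$ and complementing all bases preserves moves and balance, and it replaces $d_2$ by $2k-d_2$. By Proposition 7, we may therefore assume $d_2\le k$. The configuration then consists of middle parts $R_1,\dots,R_m$ and low parts $Z_1,\dots,Z_h$, with $m+h=k$.

*Step 1: a generic block matrix.* Let $\Xi$ have the two zero blocks of $A$ and independent indeterminates elsewhere. Let $\mathcal R$ be the ring generated by its maximal minors. We claim that sending minors to brackets defines a homomorphism $\pi:\mathcal R\to\mathcal B(M)$. The argument is classical; compare [St].

Let $\mathcal P$ be the ring generated over $\mathbb Z$ by the maximal minors of a fully generic matrix. It is defined by quadrics, and the standard monomials form a basis [BV, §4]. The defining quadrics vanish under ev, so by Proposition 7 they hold in $\mathcal B(M)$. This gives a homomorphism $\mathcal P\to\mathcal B(M)$.

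Order $E_1$ before $E_2$. If $r_1-2\le|B\cap E_1|\le r_1$, the diagonal of $\Xi_B$ avoids the zero blocks. For a diagonal term order, distinct standard monomials in these minors have distinct leading terms. All other maximal minors of $\Xi$ vanish, and their index sets are non-bases of $M$.

Thus the kernel of $\mathcal P\to\mathcal R$ is spanned by standard monomials containing one of these other minors. They vanish in $\mathcal B(M)$, which proves the claim.

For the rest of this proof, compute $\langle X\rangle$ and $v_X$ in $\Xi$. Formula (1) still holds. For middle parts $R,R'\subseteq E_2$, cofactor expansion gives $v_{R'}=\sum_{e\in R'}\pm\langle R'-e\rangle\,\Xi_e$. Hence
$$\det(v_R,v_{R'})=\sum_{e\in R'-R}\pm\langle R+e\rangle\langle R'-e\rangle.\tag{8}$$

*Step 2: transfer from a summand.* Extend $M|E_1$ to $N$ by elements $g_1,\dots,g_m$, where $g_j$ is a copy of the element of $T$ spanned by $R_j$. The matroid $N$ arises from a restriction of $M_1$ by parallel extensions. So it is quadratic and satisfies Theorem 1.

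Let $\mu$ be a bracket monomial of multidegree $x|E_1+g_1+\dots+g_m$. It has $k$ brackets. Evaluate them on the rows $P_1\cup P_0$, using the columns of $\Xi$ for $E_1$ and using $v_{R_j}$ for $g_j$. Multiply by $\langle Z_1\rangle\cdots\langle Z_h\rangle$, and call the result $\Phi(\mu)$. The map $\Phi$ respects alternation and the syzygies.

If some bracket contains three of the $g_j$, then $\Phi(\mu)=0$. Otherwise, if $n$ brackets contain two of them, exactly $n+h$ contain none. Up to sign, $\Phi(\mu)$ can therefore be grouped into factors of the forms
$$\det(v_S,v_{R_j}),\qquad\langle F\rangle\langle Z_l\rangle,\qquad\langle F\rangle\langle Y\rangle\det(v_{R_j},v_{R_l}),$$
where $F,S,Y\subseteq E_1$ have sizes $r_1,\ r_1-1,\ r_1-2$. By (1), the first two are maximal minors of $\Xi$ up to sign. By (1) and (8), the third is a quadric in maximal minors. So $\Phi(\mu)\in\mathcal R$.

If $\mu$ contains a non-basis of $N$, the factor containing that bracket vanishes under the specialization $\Xi\mapsto A$. This factor is multihomogeneous and has degree at most two in the minors. By Proposition 7, its image under $\pi$ is zero.

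Hence $\pi\Phi$ is a well-defined additive map from one multigraded piece of $\mathcal B(N)$ to $\mathcal B(M)$. Up to sign, each monomial in the statement is the image of a product $\prod_j[S_jg_j]\prod_l[F_l]$ of bases of $N$. All these products agree up to sign in $\mathcal B(N)$. So our two monomials agree up to sign, and applying ev shows that they are equal. ∎

### 4.3 Proof of Proposition 8

Label the sides so that $d_2\le k$, and put $m=d_2$. A balanced configuration on either side has $m$ middle parts. Its other parts are high on side 1 and low on side 2.

Say that configurations $\mathbf S$ on side 1 and $\mathbf R$ on side 2 *fit* if $\sigma(\mathbf S)+\sigma(\mathbf R)\le k$. For balanced configurations, this says that each middle type occurs at most $m$ times in total. By Hall's theorem, that holds exactly when their parts can be matched into $k$ bases of $M$.

Every multiset of $k$ bases with union $x$ can be made balanced by moves. Indeed, given a high–low basis and a low–high basis, apply Lemma 9 on both sides. The resulting four middle parts can be matched into two bases. It therefore suffices to show that all balanced monomials of multidegree $x$ are equal.

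For each configuration $\mathbf X$, use Lemma 9 to fix a balanced configuration $\mathbf X^\flat$ with $\sigma(\mathbf X^\flat)\le\sigma(\mathbf X)$. Take $\mathbf X^\flat=\mathbf X$ if $\mathbf X$ is balanced. If $\mathbf S$ fits some $\mathbf R$, let $\chi(\mathbf S)\in\mathcal B(M)$ be the monomial obtained by matching $\mathbf S^\flat$ with $\mathbf R^\flat$. By Lemma 13, it depends neither on $\mathbf R$ nor on the matching. The same lemma gives
$$\chi(\mathbf S)=\chi(\mathbf S')\quad\text{whenever }\mathbf S,\mathbf S'\text{ fit a common }\mathbf R.\tag{9}$$
We must show that $\chi$ is constant.

Let $\beta_j$ be the minimum of $\sigma_j$ over configurations on side 2. Comparison with a balanced configuration gives $|\beta|\le m=2k-d_1$. Lemma 12 on side 2, with $c=k-s$, gives the following statement.

> $(*)$ Let $s\in\mathbb Z^3$ satisfy $s+\beta\le k$. Suppose its pairwise coordinate sums are at most $d_1$, except that one may equal $d_1+1$. Then $s+\sigma(\mathbf R)\le k$ for some $\mathbf R$.

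Call $\mathbf S$ *admissible* if $\sigma(\mathbf S)+\beta\le k$. By (7) and $(*)$, these are exactly the configurations on which $\chi$ is defined. By Lemma 10, it suffices to compare admissible $\mathbf S,\mathbf S'$ that differ by one move.

Write $\sigma(\mathbf S)=\rho+u$ and $\sigma(\mathbf S')=\rho+u'$, where $\rho$ comes from the $k-2$ unchanged parts. Let $d$ be the dimension of the changed pair. Call $u,u'$ *close* if the pairwise coordinate sums of $\max(u,u')$ are at most $d$, except that one may equal $d+1$.

If $u,u'$ are close, apply $(*)$ to $s=\rho+\max(u,u')$. Then (9) gives $\chi(\mathbf S)=\chi(\mathbf S')$. Equal vectors are close, which covers $d=0$ and $d=4$. If $d=2h+1$ and $u\ne u'$, then $\max(u,u')$ is a permutation of $(h+1,h+1,h)$, so the vectors are again close.

There remains the case $d=2$ with $u\ne u'$. Put $\gamma=k-\beta-\rho\ge0$.

*Suppose $\gamma\ge1$.* Call a pair *mixed* if its vector $\sigma$ is at most $(1,1,1)$. Replacing the changed pair by any mixed pair with the same union gives an admissible configuration. Any two mixed pairs have close vectors. A pair that is not mixed has some type $jj$. By Lemma 11(2b), a mixed pair of some type $jl$ has the same union, and the vectors of these two pairs are close. So at most three close steps connect $\mathbf S$ to $\mathbf S'$, and $\chi(\mathbf S)=\chi(\mathbf S')$.

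*Suppose some coordinate of $\gamma$ is zero*, say $\gamma_3=0$. Then $\sigma_3(\mathbf S)=\sigma_3(\mathbf S')=k-\beta_3$. Choose $\mathbf R$ with $\sigma_3(\mathbf R)=\beta_3$. For $j=1,2$, (7) gives
$$\sigma_j(\mathbf S)+\sigma_j(\mathbf R)\le d_1-(k-\beta_3)+d_2-\beta_3=k,$$
and the same holds for $\mathbf S'$. Both configurations fit $\mathbf R$, so (9) applies.

Thus all monomials of multidegree $x$ in the $y_B$ are equal. By Proposition 7, $M$ is quadratic. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** By Proposition 7, it suffices to show that every regular matroid is quadratic. We induct on the number of elements, using (S1).

- Direct sums preserve the property. Moves in either summand lift to the sum, and the bases of the two summands can be re-paired by moves.
- 2-sums preserve it by [Sh].
- Graphic matroids are quadratic by [Bl], and cographic matroids are quadratic by duality.
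- Signed-graphic matroids, including $R_{10}$, are quadratic by [Mc].

Every remaining case is covered by Proposition 8. ∎

**Proof of Corollary 2.** Since $M$ is quadratic, it suffices to connect any two ordered pairs of bases with the same union. This includes interchanging the two bases of a pair.

After contracting the common elements and deleting the unused ones, the ordered pairs correspond to the block bases of a regular matroid. Let $K$ be an equivalence class of block bases under symmetric exchanges. The block bases occurring in any one equation of $D\delta_A=0$ or $U\delta_A=0$ differ pairwise by a symmetric exchange. Hence $\delta_A\cdot\mathbf 1_K$ is harmonic. By Theorem 3, $K$ contains every block basis. ∎
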